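# Two Gapless Phases and a Phase Transition in the Frustrated 3-Leg Quantum Spin Ladder

Claude

*Autonomous unpublished manuscript*

**Abstract**

The spin-½ antiferromagnetic (AF) Heisenberg model on a 3-leg ladder is studied with leg coupling $J$, rung coupling $J'$, and a frustrating coupling $J''$ between the top and bottom chains. It is proved that the system is gapless and undimerized whenever $|J''-J'|\ge C_0J$, where $C_0$ is an absolute constant. On a ring of $L$ rungs, the first excited level contains a triplet and lies between $2J/3L$ and $3\pi^2J/L$ above the ground state. Excitations that are odd under exchange of the outer chains have a gap. The regions $J''<J'$ and $J''>J'$ are distinguished by a string order parameter, which is at least ½ in the first and exactly zero in the second. For strong rungs this proves that a phase transition occurs at $J''_c=J'+O(J)$. The proof rests on a Lee–Yang property of the Heisenberg chain that survives weak retarded interactions of either sign.

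## 1. Introduction

The Lieb–Schultz–Mattis theorem [1] leaves two possibilities for a spin-½ ladder with an odd number of legs: gapless excitations, or degenerate ground states such as dimerized ones. Frustration can turn one into the other. We consider this question for

$$
H=J\sum_{j=1}^L\sum_{r=1}^3\vec S_{j,r}\cdot\vec S_{j+1,r}
+\sum_{j=1}^L\Big[J'\,\vec S_{j,2}\cdot(\vec S_{j,1}+\vec S_{j,3})+J''\,\vec S_{j,1}\cdot\vec S_{j,3}\Big], \tag{1.1}
$$

with $J>0$, $J',J''\ge0$, and periodic boundary conditions of even length $L\ge4$.

Ichinose and Kayama [2] studied (1.1) by bosonization at weak rung coupling. From an approximate effective potential they predicted a transition to a gapped phase at a critical value of $J''$, leaving open whether that value is zero. Kawano and Takahashi [3] found a dimerized state numerically at $J''=J'$. Later field-theoretical and numerical studies [4, 5, 6] found gapless phases on both sides of this point. The most precise of them, by Fuji, Nishimoto, Nakada and Oshikawa [6], places the transitions at $|J''-J'|\approx0.283J$ for strong rungs.

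To our knowledge, neither the gapless phases nor a transition has been established rigorously. The recent proof of the Haldane gap and its extensions [7] concern gapped systems. The strong-rung expansion gives a Heisenberg chain at first order, but that chain has no gap with which to control the higher orders.

In this paper we prove the existence of both gapless phases and of a transition between them. Let $\vec S_j$ be the total spin of rung $j$, and let $R_j$ exchange its spins 1 and 3. Put

$$
\delta=|J''-J'|,\qquad \epsilon={\rm sign}(J'-J''),\qquad \mathcal G(i,j)=(-1)^{i-j}\langle S^z_iS^z_j\rangle .
$$

**Main result.** *There is an absolute constant $C_0$ such that the following statements hold for $\delta\ge C_0J$.*

**(i)** *The ground state is a unique singlet. The first excited level contains a triplet, and*

$$
\frac{2J}{3L}\le E_1-E_0\le\frac{3\pi^2J}{L}. \tag{1.2}
$$

**(ii)** *Let $A,B$ act on disjoint intervals containing rungs $i,j$ at distance $r\ge2$. In the ground state,*

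$$
|\langle AB\rangle-\langle A\rangle\langle B\rangle|\le C_{A,B}\,\mathcal G(i,j),\qquad 0\le\mathcal G(i,j)\le C(\ln r)^{-1/2}. \tag{1.3}
$$

*Here $C_{A,B}$ depends only on the norms and support lengths of $A$ and $B$. In particular, there is no dimer or Néel long-range order.*

**(iii)** *Every state with $\prod_jR_j=-1$ has energy at least $E_0+\delta/4$.*

**(iv)** *For any infinite-volume limit $\omega$ of the ground states, the string order parameters*

$$
\mathcal O_\pm=\lim_{n\to\infty}\frac1n\sum_{r=1}^n(\pm1)^r\,\omega(R_1R_2\cdots R_r) \tag{1.4}
$$

*satisfy $\mathcal O_\epsilon\ge\frac12$ and $\mathcal O_{-\epsilon}=0$.*

For $J'>C_0J$, statement (iv) shows that $\mathcal O_+$ is not analytic in $J''$. Its vanishing point $J''_c=\inf\{J''\ge0:\mathcal O_+=0\}$ obeys

$$
0<J'-C_0J\le J''_c\le J'+C_0J . \tag{1.5}
$$

Our method builds on the Lee–Yang theorem and its quantum versions [8]. These have recently been applied to gaps induced by a field [9] and extended to fermions [10]. Our starting point, property (P1) below, is the contraction-semigroup argument of Ref. [11]. Classical Lee–Yang theorems with many-body terms appear in Ref. [12], and our induction on the volume follows Dobrushin [13]. Bounding all correlations by one two-point function goes back to work on ferromagnets [14], and string operators have been used to distinguish gapless phases in Ref. [15]. The new ingredient is a Lee–Yang property that tolerates frustrated, retarded interactions uniformly in length and temperature.

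In Sect. 2 we develop this property for a single chain. In Sect. 3 we integrate out the excited rung states of (1.1) exactly and prove (i)–(iv). Section 4 states what remains open, and two appendices contain auxiliary proofs. We use units in which $J=4$. Unless indicated otherwise, $C$ and $K$ denote absolute constants that may change from line to line.

## 2. AF Heisenberg model on a single chain

Let $d_j$ be fermion operators on the ring, and put $\sigma_j=1-2d_j^\dagger d_j$. With the Néel state as the vacuum, the Jordan–Wigner form of the Heisenberg chain is

$$
H_0=\sum_{b=(x,y)}(\pm2\eta_b-\sigma_x\sigma_y),\qquad \eta_b=d_x^\dagger d_y^\dagger+d_yd_x . \tag{2.1}
$$

The signs depend on the boundary condition and play no role. We shall show that ferromagnetic Ising bonds, in both space and time, can be removed from $e^{-\tau H_0}$ without destroying its Lee–Yang property. These spare bonds will absorb the perturbation in Sect. 3.

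**Space-time algebra.** Let $\Lambda=\mathbb Z_L\times\mathbb Z_M$ with $M\ge3$, and write its sites as $x=(j,t)$. Let $\mathfrak A$ be the tensor product, over the time slices $t$, of the even fermion algebra of the ring.

A *monomial* is an even product of Majorana operators on one site or one horizontal bond. A bond monomial is called *odd* if it has one Majorana operator at each end. The other monomials are products of $\sigma$'s, up to a phase. The monomials inside $X\subset\Lambda$ generate an algebra $\mathfrak A_X$, and the algebras of disjoint sets commute.

Define an antilinear automorphism by $(d^\dagger)^*=id$ and $d^*=-id^\dagger$. It is an involution on $\mathfrak A$, with $\sigma^*=-\sigma$ and $\eta_b^*=\eta_b$. Note that it is not the adjoint. We call $O$ *self-conjugate* if $O^*=O$.

With $P_x=(1+\sigma_x)/2$, introduce the gates

$$
D_x(z)=P_x+z(1-P_x),\qquad
g_{xy}=\exp\big[w\,\eta_{xy}+w'(d_x^\dagger d_y-d_y^\dagger d_x)\big], \tag{2.2}
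$$

where $xy$ is a horizontal bond and $w,w'$ are real. A *word* is a product of gates in which each $D$ has its own variable. An *evaluated word* has these variables fixed in the closed unit disc.

We use the following terminology.

- A polynomial is *LY* if it has no zero in the open unit polydisc or vanishes identically. By Hurwitz's theorem, this is preserved by limits and by fixing variables in the closed disc.
- A linear functional $\Phi$ on $\mathfrak A$ is *stable* if $\Phi(g)$ is LY for every word $g$.
- An operator $F$ is *LY* if $\Phi(gFg')$ is LY for all stable $\Phi$ and all words $g,g'$.
- A *reference operator* is a multiple of $gFg'$, where $F$ is self-conjugate and LY, and $g,g'$ are evaluated words.
- We write $\Gamma\preceq N$ if $|\Phi(\Gamma)|\le|\Phi(N)|$ for every stable $\Phi$.

Fix $0<\kappa\le\frac12$. The Ising bonds are the mutually commuting maps

$$
\mathcal B_{xy}O=\begin{cases}O+\kappa\,O\sigma_x\sigma_y,& xy\text{ horizontal},\\ O+\kappa\,\sigma_xO\sigma_y,& x=(j,t),\ y=(j,t+1).\end{cases} \tag{2.3}
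$$

The following properties are proved in Appendix A. In them, $N$ is a reference operator and $\Phi$ is stable.

**(P1)** The functional $\Phi_0(O_1\otimes\cdots\otimes O_M)={\rm tr}(O_M\cdots O_1)$ is stable.

**(P2)** The relation $\preceq$ is preserved by each $\mathcal B_{xy}$, and by multiplication on either side by evaluated words.

**(P3)** $N^*\preceq N$. If $\Gamma\preceq N$, then for both signs

$$
|\Phi(\Gamma)|\pm|\Phi(\Gamma^*)|\le|\Phi(N)|\pm|\Phi(N^*)| .
$$

**(P4)** If $\Gamma\preceq N$ and the supports of the monomials $O_1,\dots,O_m$ have union $W$, then $O_1\cdots O_m\Gamma\preceq K^mP_WN$, where $P_W=\prod_{x\in W}P_x$.

**(P5)** If $F=F^*$ and $FP_x-N\preceq\frac12N$, then $F$ is LY.

**Polymer perturbations.** Assign a self-conjugate activity $\rho_X\in\mathfrak A_X$ to each nonempty connected set $X$. For $W\subset U\subset\Lambda$, define

$$
\Xi_U=\sum_{\{X_i\}\text{ disjoint in }U}\ \prod_i\rho_{X_i},\qquad
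F_U=\mathcal B_U\Xi_U,\qquad N_U(W)=P_W\,\mathcal B_U\Xi_{U\setminus W}, \tag{2.4}
$$

where $\mathcal B_U$ is the product of the bonds inside $U$.

The projector $P_W$ turns each bond from $W$ to a site $y\notin W$ into a left or right factor $1+\kappa\sigma_y$. This factor is a multiple of an evaluated gate. Hence $N_U(W)$ is a reference operator whenever $F_{U\setminus W}$ is LY.

Call $U$ *good* if, for all $V\subset U$ and $x\in V$,

$$
F_V-\mathcal B_V\Xi_{V\setminus x}=\sum_{x\in X\subset V}\mathcal B_V(\rho_X\Xi_{V\setminus X})\ \preceq\ \tfrac18N_V(x). \tag{2.5}
$$

Multiplication by $P_x$ on either side gives

$$
F_VP_x-N_V(x)\preceq\tfrac18N_V(x),\qquad P_xF_V-N_V(x)\preceq\tfrac18N_V(x). \tag{2.6}
$$

By (P5) and induction from $F_\emptyset=1$, the operator $F_V$ is LY for every good $V$.

Suppose now that all proper subsets of $U$ are good. Let $W\subset U$ be nonempty, and let $y\in V=U\setminus W$ be adjacent to $W$. Since $F_V$ is LY, we have $F_V(1-P_y)\preceq F_VP_y$. Therefore

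$$
2\kappa\,F_VP_y\preceq F_V(1+\kappa\sigma_y),
$$

and the same holds for multiplication on the left. Using (2.6) and restoring the other factors of $N_U(W)$, we obtain

$$
N_U(W\cup y)\preceq\kappa^{-1}N_U(W). \tag{2.7}
$$

Next take disjoint connected sets $X_i\subset U$ with union $X$, sites $x_i\in X_i$, and arbitrary $O_i\in\mathfrak A_{X_i}$. Each $O_i$ is a sum of at most $4^{|X_i|}$ products of at most $2|X_i|$ monomials, with coefficients bounded by $\|O_i\|$. Apply (P4) with $\Gamma=N=F_{U\setminus X}$, then the bonds touching $X$, and then (2.7) along a spanning tree of each $X_i$. This gives, with an absolute constant $K_1$,

$$
\mathcal B_U(O_1\cdots O_n\,\Xi_{U\setminus X})\preceq\prod_i\Big[(K_1/\kappa)^{|X_i|}\|O_i\|\Big]\,N_U(\{x_1,\dots,x_n\}). \tag{2.8}
$$

By induction on $|U|$, the whole of $\Lambda$ is therefore good if

$$
\sum_{X\ni x}(K_1/\kappa)^{|X|}\,\|\rho_X\|\le\tfrac18\qquad\text{for all }x . \tag{2.9}
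$$

**An improved bound for odd bonds.** Condition (2.9) does not cover $e^{-\tau H_0}$ itself. There $\kappa$ is of order $\tau$, and a term extending over $n$ bonds is only of order $\tau^n$. We show that an odd bond costs $\kappa^{-1/2}$ instead of $\kappa^{-1}$. In the rest of this section, all sets lie in one time slice.

Let $V$ be good, let $y\in V$, and let $x\notin V$ be adjacent to $y$. Suppose that $\Gamma\in\mathfrak A_V$ and $\Gamma\preceq N_V(y)$. We claim that, for a monomial $O$ on the bond $xy$,

$$
O\,\Gamma\,(1+\kappa\sigma_x\sigma_y)\preceq K\kappa^{-s}\,P_xF_V(1+\kappa\sigma_y),\qquad
s=\begin{cases}\frac12,&O\text{ odd},\\ 1,&\text{otherwise}.\end{cases} \tag{2.10}
$$

By (P3), both self-conjugate parts of $\Gamma$ satisfy the hypothesis, so we may assume $\Gamma=\Gamma^*$. Insert $P_x+(1-P_x)$ on the right of the left-hand side. The second term is the conjugate of the first with $O$ replaced by $O^*$. By (P3) again, it is enough to bound the first term.

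Fix a stable $\Phi$ and put

$$
\Phi_1(\,\cdot\,)=\Phi\big(\,\cdot\,(1+\kappa\sigma_y)P_x\big),\qquad p=\Phi_1(F_VP_y),\qquad q=\Phi_1(F_V(1-P_y)).
$$

The LY property gives $|q|\le\frac{1-\kappa}{1+\kappa}|p|$. Consequently

$$
|\Phi_1(F_V)|\ge|p|-|q|\ge\kappa|p|,\qquad \mathcal D\equiv|p|^2-|q|^2\le\frac2\kappa|\Phi_1(F_V)|^2 . \tag{2.11}
$$

If $O$ is not odd, then $|\Phi_1(O\Gamma)|\le|\Phi_1(N_V(y))|\le\frac87|p|$, and (2.10) follows.

If $O$ is odd, consider $F_\pm=F_V\pm\Gamma/8$. Both operators are LY by (2.6) and (P5), and $P_yF_\pm\preceq2F_VP_y$. Put $p_\pm=\Phi_1(P_yF_\pm)$ and $q_\pm=\Phi_1((1-P_y)F_\pm)$. Multiplying the two inequalities of (P3) gives

$$
|p_\pm|^2-|q_\pm|^2\le4\mathcal D . \tag{2.12}
$$

Let $m_\pm=\Phi_1(d_x^\dagger d_y^\dagger F_\pm)$ and $m'_\pm=\Phi_1(d_x^\dagger d_yF_\pm)$. Since $P_x$ commutes with $F_\pm$,

$$
\Phi_1\big(D_x(u)g_{xy}D_y(z)F_\pm\big)=p_\pm\cosh w+zq_\pm\cos w'+u\,(m_\pm\sinh w+z\,m'_\pm\sin w').
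$$

This polynomial is LY for all real $w,w'$. Setting $w'=0$, and then $w=0$, yields

$$
|q_\pm|+|m_\pm\sinh w|\le|p_\pm|\cosh w,\qquad |q_\pm\cos w'|+|m'_\pm\sin w'|\le|p_\pm| .
$$

Optimizing over $w$ and $w'$ shows that $|m_\pm|^2$ and $|m'_\pm|^2$ are at most $|p_\pm|^2-|q_\pm|^2$.

The operator $OP_x$ is a sum of $d_x^\dagger d_y^\dagger$ and $d_x^\dagger d_y$ with coefficients of modulus one, and $\Gamma=4(F_+-F_-)$. Hence $|\Phi_1(O\Gamma)|\le32\sqrt{\mathcal D}$ by (2.12). Together with (2.11), this proves (2.10).

We now iterate the estimate. Assume that all proper subsets of $U$ are good. Let $O$ be a product of monomials, one on each of $\ell\ge1$ consecutive bonds, with $f$ of them odd. Let $X\subset U$ be the set of their sites. Then, for $x\in X$,

$$
\mathcal B_U(O\,\Xi_{U\setminus X})\preceq(K/\kappa)^{\ell}\,\kappa^{f/4}\,N_U(x). \tag{2.13}
$$

To see this, split the bonds at $x$ into two arcs. If they form the whole ring, let one arc be a single bond at $x$, chosen not to be odd when $f=1$. One nonempty arc, $x=y_0,y_1,\dots,y_n$, contains $f'\ge f/2$ odd bonds. For the whole ring we take the long arc. Put $V_k=(U\setminus X)\cup\{y_k,\dots,y_n\}$.

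We start from

$$
\mathcal B_{V_n}\Xi_{U\setminus X}=N_{V_n}(y_n)+N_{V_n}(y_n)^*\preceq2N_{V_n}(y_n)
$$

and apply (2.10) to the bonds $y_ky_{k+1}$ for $k=n-1,\dots,0$. For $k\ge1$ the operator on its right-hand side is exactly $N_{V_k}(y_k)$, so the steps can be chained. Their total cost is $2K^n\kappa^{-n+f'/2}$.

Next insert the remaining $\ell-n$ monomials by (P4), and apply the remaining Ising bonds. The order of the monomials affects only a sign. The bound becomes a multiple of $N_U(W)$, where $W\ni x$ is the site set of the other arc. For the whole ring $W=\{x,y_n\}$, and we also use (2.6) at $y_n$. Finally, $\ell-n$ applications of (2.7) give (2.13).

**The Heisenberg evolution.** Put $I=\sum_{b=(x,y)}\sigma_x\sigma_y$ and $\kappa=\tanh(\tau/2)$. In the interaction picture,

$$
Y\equiv e^{-\tau I/2}e^{-\tau H_0}e^{-\tau I/2}
=\mathcal T\exp\int_{-\tau/2}^{\tau/2}\!ds\sum_b(\mp2\eta_b)\prod_{b'=b\pm1}\big[\cosh2s+(\sigma\sigma)_{b'}\sinh2s\big]. \tag{2.14}
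$$

Expand the exponential and the brackets, and group the factors into clusters connected through shared sites. This writes $Y$ in the polymer form $\Xi$ of (2.4), with self-conjugate activities.

Let $\mathcal V_jO=O+\kappa\sigma_jO\sigma_j$, and put $\tilde Y=\prod_j(1+\kappa)\mathcal V_j^{-1}Y$. This operation multiplies a product of Majorana operators by $e^\tau$ for each site carrying exactly one of them. So $\tilde Y$ has the same polymer form.

Consider a cluster with $v$ factors $\eta$ and $i\le2v$ factors $\sigma\sigma$, covering $\ell$ distinct bonds. Put $e=v+i-\ell$. At most $2e$ of the $\eta$'s share a bond with another $\eta$, so $f\ge v-2e$.

The time integral contributes at most $C^v\tau^{v+i}/v!$. There are at most $C^vv!$ ordered choices of such a cluster through a given site. By (2.13), the left-hand side of (2.5) is bounded by $N_V(x)$ times

$$
\sum_{v\ge1}C^v\max\tau^{\,e+f/4}\le\sum_{v\ge1}(C\tau^{1/4})^v .
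$$

We fix $\tau$, once and for all, so small that this sum is at most $\frac18$. By induction the whole slice is good, and $\tilde Ye^{\tau I/2}$ is LY. After absorbing a constant, we have proved

$$
e^{-\tau H_0}=\prod_{b=(x,y)}(1+\kappa\sigma_x\sigma_y)\cdot\Big(\prod_j\mathcal V_j\Big)T,\qquad T\text{ an LY operator}. \tag{2.15}
$$

The functional $\Phi_T(O)=\Phi_0(T^{\otimes M}O)$ is thus stable. Inside the trace, the horizontal bonds (2.3) supply the first factor of (2.15), and the vertical bonds supply the maps $\mathcal V_j$. Hence

$$
\Phi_0\big((e^{-\tau H_0})^{\otimes M}O\big)=\Phi_T(\mathcal B_\Lambda O)\qquad\text{for all }O\in\mathfrak A . \tag{2.16}
$$

This identity allows us to apply (2.8) and (2.9) to the Heisenberg chain with any sufficiently weak self-conjugate polymer interaction.

## 3. AF Heisenberg model on the frustrated 3-leg ladder

**Fermion representation.** An isolated rung has the following levels.

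| Multiplet | $R$ | Energy |
|---|---|---|
| doublet | $+1$ | $-J'+J''/4$ |
| doublet | $-1$ | $-3J''/4$ |
| quartet | $+1$ | $J'/2+J''/4$ |

The doublet with $R=\epsilon$ is lowest, and all other states lie at least $\delta$ above it. Projected onto this doublet, the three spins are $(\frac23,-\frac13,\frac23)\vec S_j$ for $\epsilon=+1$ and $(0,1,0)\vec S_j$ for $\epsilon=-1$. In both cases the projected leg coupling is $J\vec S_j\cdot\vec S_{j+1}$.

On one rung, let $\nu=\sin\pi S^z=\pm1$, and let $\theta$ be reversal of all three spins followed by complex conjugation. Choose an orthonormal basis $e_0,\dots,e_3$ of the space $\nu=1$ that diagonalizes the rung energy, $R$ and $S^z$. Let $e_0$ belong to the lowest doublet, and let $e_3$ have $S^z=-\frac32$. The identification

$$
|+\rangle\otimes|k\rangle=e_k,\qquad|-\rangle\otimes|k\rangle=\theta e_k
$$

splits the rung into a qubit and a *label* $k$. The rung energy and $R$ depend only on the label.

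Put $\sigma_j=(-1)^j\nu_j$, and let $a_j^\dagger$ lower $\sigma_j$. Define $d_j=(\prod_{i<j}\sigma_i)a_j$. A leg bond conserves $\sigma_j\sigma_{j+1}$, so it is an even fermion operator on two sites. We write the closing bond with antiperiodic boundary conditions, and call the resulting Hamiltonian $\hat H$.

The fermion parity is $(-1)^{S^z_{\rm tot}}$. Thus $\hat H=H$ for even $S^z_{\rm tot}$. For odd $S^z_{\rm tot}$, the transverse couplings of the closing bond are reversed. By Appendix B, $\hat H$ and $H$ have the same ground states, and all of them are singlets.

The antiunitary operator $e^{i\pi S^z/2}\theta$, applied to all rungs, leaves each leg bond invariant. It reverses $\sigma_j$, maps $a_j^\dagger a_{j+1}^\dagger$ to its adjoint, and maps $a_j^\dagger a_{j+1}$ to minus its adjoint. On the qubits of a bond it therefore acts as the conjugation $*$ of Sect. 2. On the labels it acts by

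$$
(|k'\rangle\langle k|)^*=s_ks_{k'}|k'\rangle\langle k|,\qquad s_0=s_1=s_2=1,\quad s_3=-1 . \tag{3.1}
$$

Extend $*$ to the labels by (3.1). Up to a constant, we then have

$$
\hat H=H_0+\sum_j\mathcal E_j+\sum_bV_b , \tag{3.2}
$$

with every term self-conjugate. The label energy $\mathcal E_j$ is zero for $k=0$ and at least $\delta$ otherwise. The operators $V_b$ satisfy $\|V_b\|\le C$ and $\langle00|V_b|00\rangle=0$, and they conserve the product of the two $R$'s on $b$.

**Integrating out the excited rungs.** Let $\beta=M\tau$ and $Z={\rm tr}\,e^{-\beta\hat H}$. In each time slice we write

$$
e^{-\tau\hat H}=e^{-\tau H_0}\,\mathcal T\exp\Big(-\int_0^\tau ds\,\Big[\sum_j\mathcal E_j+\sum_be^{sH_0}V_be^{-sH_0}\Big]\Big). \tag{3.3}
$$

Following Araki [16], expand $e^{sH_0}V_be^{-sH_0}=\sum_\alpha V_{b,\alpha}(s)$ in nested commutators, where $\alpha\ni b$ is the arc of bonds involved. Each commutator costs a factor 6 in norm, and it either stays within the arc or extends one of its two ends.

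The total norm of the terms with $n+1$ bonds is therefore majorized by the solution of $\dot x_n=6(n+1)x_n+12x_{n-1}$, namely

$$
x_n(s)=\|V_b\|\,e^{6s}\,\frac{(2e^{6s}-2)^n}{n!}. \tag{3.4}
$$

This decays faster than any exponential in $n$. Each $V_{b,\alpha}$ acts only on the two labels of $b$. It keeps the symmetries of $V_b$ and its vanishing $00$ block.

Expand (3.3) in the vertices $V_{b,\alpha}(s)$, and sum over the histories of the labels. Cut each history at the vertices acting on that label, and call a piece with $k\ne0$ a *link*. A link of length $l$ has weight at most $e^{-\delta l}$. Every vertex touches a link, because its $00$ block vanishes.

The *footprint* of a vertex consists of the sites of $\alpha$ in its slice. The footprint of a link consists of the sites $(j,t)$ through which it passes. Group the vertices and links into clusters connected by overlapping footprints, and let $\rho_X\in\mathfrak A_X$ be the sum of the clusters with footprint $X$. The signs (3.1) cancel around each closed history, so $\rho_X^*=\rho_X$.

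Disjoint clusters factorize. By (2.16), we obtain the exact representation

$$
Z=\Phi_T(F_\Lambda). \tag{3.5}
$$

Right multiplication of $F_\Lambda$ by $P_x$ or $\sigma_x$ inserts that operator in the trace at the beginning of the slice of $x$.

We claim that, for every fixed $\mu$ and all sufficiently large $\delta$,

$$
\sum_{\text{clusters }c:\ x\in X(c)}e^{\mu|X(c)|+\delta l(c)/4}\,\|c\|\le\frac{C_\mu}{\delta}, \tag{3.6}
$$

uniformly in $L$ and $M$. Here $l(c)$ is the total length of the links, and the sum includes the time integrals.

To prove this, first consider a *bubble*, meaning a component connected through links alone. Give it the factor $e^{(\mu+2)|X|+\delta l/4}$. A link of length $l$ meets at most $l/\tau+2$ slices, and a vertex has at most four link ends. For $\delta\ge4(\mu+2)/\tau$, each link therefore retains a weight $e^{-\delta l/2}$. By (3.4), the sum over $\alpha$ and the labels at each vertex is at most $C_\mu$.

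A bubble with $v\ge2$ vertices has a spanning tree of $v-1$ links, and each of these integrates to at most $2/\delta$. The number of tree shapes is at most $C^v$. A bubble with fewer than two vertices contains a link of length $\beta$. One factor $e^{|X|}$ pays for the position of $x$ in the footprint. So the bubbles through $x$, weighted with $e^{(\mu+1)|X|+\delta l/4}$, sum to at most

$$
\sum_{v\ge2}C_\mu^v\,\delta^{1-v}+C_\mu e^{-\delta\beta/2}\le C'_\mu/\delta .
$$

The norm of a cluster is at most the product of the weights of its bubbles. We now use the standard tree estimate [13]: if $\sum_{\gamma\ni x}w(\gamma)e^{|\gamma|}\le a\le1$ for every $x$, then the overlap-connected collections covering $x$ have total weight at most $a$. This proves (3.6).

Fix $\mu=1+\ln(K_1/\kappa)$, and take $C_0$ so large that the right-hand side of (3.6) is at most $\frac1{16}$. Then (2.9) holds with room to spare.

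**Correlation functions.** Brackets now denote time-ordered thermal averages for $\hat H$. Averages of self-conjugate operators are real, and in particular $\langle\sigma_x\rangle=0$. Put $G=\langle\sigma_x\sigma_y\rangle$ for $x\neq y$. Since $F_\Lambda$ is LY, $1+hh'G\ne0$ for all $h,h'>0$. Hence $G\ge0$.

Let $A$ and $B$ be observables on intervals containing $x$ and $y$, commuting with $S^z_{\rm tot}$. Insert them at the beginnings of the slices of $x$ and $y$. If the two slices coincide, assume that the intervals are disjoint.

We treat $A$ and $B$ as additional vertices, and root the trees in the proof of (3.6) at them. The clusters containing $A$, $B$, or both then have weighted sums bounded by $C_A$, $C_B$, or $C_AC_B$. These constants depend only on norms and support lengths. If a bounded one-rung observable has zero matrix element between labels $0$ and $0$, it must touch a link, and its constant is $O(1/\delta)$.

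Suppose that $A=A^*$ and $\langle A\rangle=0$. For real $a$, write

$$
i\sigma_x+aA=(1-iaA\sigma_x)\,i\sigma_x .
$$

The factor $\sigma_x=D_x(-1)$ can be absorbed into the stable functional. The operator $-iA\sigma_x$ is self-conjugate. For $|a|\le a_A$, with $a_A$ of order $1/C_A$, the first factor therefore changes the activities without violating (2.9).

Apply (2.8) to the cluster containing $B$ in this modified system, and then use (2.6). The result is

$$
|\langle(i\sigma_x+aA)B\rangle|\le CC_B\,|\langle(i\sigma_x+aA)P_y\rangle|=\tfrac12CC_B\,|iG+a\langle A\sigma_y\rangle| . \tag{3.7}
$$

At $a=0$ this gives $|\langle\sigma_xB\rangle|\le CC_BG$. Exchanging the two points gives $|\langle A\sigma_y\rangle|\le CC_AG$. Taking $a=a_A$, we conclude that

$$
|\langle AB\rangle-\langle A\rangle\langle B\rangle|\le C_{A,B}\,G . \tag{3.8}
$$

This holds for general $A$ as well, by decomposing it into self-conjugate parts and subtracting their means.

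To compare $G$ with the spin correlation, put $\zeta_j=2(-1)^jS^z_j-\sigma_j$. This operator vanishes on label 0, and $i\zeta_j$ is self-conjugate. For large $\delta$ we may therefore use (3.7) with $A=i\zeta_x$, $B=\zeta_y$ and $a=1$. It shows that $\langle\zeta_x\sigma_y\rangle$ and $\langle(\sigma_x+\zeta_x)\zeta_y\rangle$ are both $O(G/\delta)$. After enlarging $C_0$, we obtain

$$
(-1)^{i-j}\langle S^z_xS^z_y\rangle\ge G/8,\qquad x=(i,t),\ y=(j,t'). \tag{3.9}
$$

**Low-energy excitations.** Fix $L$ and let $\beta\to\infty$. The thermal state tends to the normalized trace on the ground space. In (3.8) we may take for $A$ and $B$ arbitrary operators on the sector $S^z_{\rm tot}=0$. The constant then depends on $L$, but not on the time separation $t$.

All ground states are singlets, so $\langle S^z_j(t)S^z_j\rangle\to0$ as $t\to\infty$. Take $A=B$ to be a rank-one projector in a ground space of dimension $n$. Then (3.8) and (3.9) give $1/n-1/n^2=0$. The ground state $|0\rangle$ is therefore unique.

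Next let $|1\rangle$ be a first excited state of $H$ with $S^z_{\rm tot}=0$. With $A=|0\rangle\langle1|$ and $B=A^\dagger$, we find

$$
e^{-t(E_1-E_0)}\le C_L\sum_n|\langle n|S^z_j|0\rangle|^2e^{-t(E_n-E_0)},\qquad t=\tau,2\tau,\dots
$$

Only triplets contribute to the sum. Hence the first excited level contains a triplet, and (B.2) gives the lower bound in (1.2).

For the upper bound we use the twisted states $\exp(\pm2\pi i\sum_jjS^z_j/L)|0\rangle$ of Ref. [1]. Their momentum differs from that of $|0\rangle$ by $\pi$. Their mean excitation energy is at most $\frac32JL(1-\cos\frac{2\pi}L)\le3\pi^2J/L$. This proves (i).

At equal times, (3.8) and (3.9) give the first inequality in (1.3) for observables commuting with $S^z_{\rm tot}$. Since the ground state is a singlet, the Wigner–Eckart theorem reduces general observables to this case. The decay of $\mathcal G$ is proved in Appendix B. This proves (ii).

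**String order and the phase transition.** Insert $\prod_{j=1}^r\epsilon R_j$ in the trace at time zero. Call a link *marked* if its label has $\epsilon R=-1$. The insertion multiplies each cluster by $(-1)^m$, where $m$ is the number of its marked links on rungs $1,\dots,r$ at time zero.

The vertices conserve the parity of the number of marked links in a cluster. A cluster that changes sign is therefore of one of two kinds:

- It has an odd number of marked links at all times, so that $l(c)\ge\beta$.
- It has marked links at time zero both inside and outside the string. It then contains a site of the first slice within distance $|X(c)|$ of an end of the string.

Write the new activities as $\rho_X+\chi_X$. By (3.6) and our choice of $\mu$,

$$
\Sigma\equiv\sum_X(K_1/\kappa)^{|X|}\|\chi_X\|\le CLe^{-\delta\beta/4}+C/\delta . \tag{3.10}
$$

For $r=L$ the second kind of cluster does not occur, and the term $C/\delta$ is absent.

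Expand in the $\chi$'s and use (2.8). Repeated use of (2.6) gives $N_\Lambda(W)\preceq(8/7)^{|W|}F_\Lambda P_W$. Hölder's inequality for traces gives $|\Phi_T(F_\Lambda P_W)|\le Z$. Therefore

$$
\Big|\Big\langle\prod_{j=1}^r\epsilon R_j\Big\rangle-1\Big|\le e^{2\Sigma}-1 . \tag{3.11}
$$

For $r=L$, the left-hand side is twice the thermal weight of the sector $\prod_jR_j=-1$. This weight is thus $O(e^{-\delta\beta/4})$ as $\beta\to\infty$. Every multiplet of $H$ has a member with $S^z_{\rm tot}=0$, where $\hat H=H$, so (iii) follows.

For $r<L$, let $\beta\to\infty$ in (3.11). If $C_0$ is large, we obtain $\epsilon^r\langle R_1\cdots R_r\rangle\ge\frac12$ for all $r$ and $L$. Hence $\mathcal O_\epsilon\ge\frac12$.

It remains to show that the other order parameter vanishes exactly. In the state $\omega$, the commuting operators $R_j$ form a stationary process with values $\pm1$. This process is mixing by (ii). Let $\mathsf s$ be its shift, and define a unitary operator on its $L^2$ space by $\mathcal Uf=R_1\cdot(f\circ\mathsf s)$. Then $\mathcal U^r1=R_1\cdots R_r$.

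By von Neumann's ergodic theorem, the limits (1.4) exist and $\mathcal O_\pm=\|u_\pm\|^2$. Here $u_\pm$ is the projection of the constant function 1 onto the eigenspace $\mathcal U=\pm1$, so

$$
u_\pm=\pm R_1\,(u_\pm\circ\mathsf s).
$$

The moduli $|u_\pm|$ are shift invariant, and hence constant. The product $u_+u_-$ changes sign under the shift, so it vanishes by mixing. Thus $\mathcal O_+\mathcal O_-=0$. This proves (iv), and with it (1.5).

## 4. Conclusion

We have shown that the frustrated 3-leg ladder is gapless and undimerized everywhere outside a strip $|J''-J'|<C_0J$. The two sides of the strip have different string orders. For strong rungs this establishes a phase transition driven by the top–bottom coupling, as predicted in Ref. [2]. It also shows that $J''_c>0$ there, and that $J''_c/J'\to1$ as $J/J'\to0$.

The results restrict the picture of Ref. [2] in two ways. For any $J$ and $J'$, a gap opened by $J''$ must close again by $J''=J'+C_0J$. Moreover, outside the strip there is no massless mode that is odd under exchange of the outer chains. Both conclusions agree with Refs. [5, 6].

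We have not proved that a gap exists inside the strip, nor determined the number or type of the transitions there. The regime in which both $J'$ and $J''$ are small compared with $J$ lies inside the strip and is not covered. We have not evaluated $C_0$, and our estimates would give a value far above the numerical 0.283 of Ref. [6]. Finally, the decay in (1.3) is much slower than the expected power law.

## Appendix A. Properties of stable functionals

We use two elementary facts about an LY polynomial $f$ that is affine in each of $n$ variables.

First, every coefficient is bounded by $|f(0)|$. To see this, set the variables of that term equal to each other, set the rest to zero, and consider the product of the roots. It follows that $|f|\le2^n|f(0)|$ on the closed polydisc.

Second, $\tilde f(z)=z_1\cdots z_n\overline{f(1/\bar z)}$ satisfies $|\tilde f|\le|f|$ on the closed polydisc. This follows from the maximum principle applied to $f(rz)$, with $r\uparrow1$.

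**Proof of (P1).** We must show that ${\rm tr}\,g$ is LY for a word $g$ on one ring. We may insert a layer of $D$ gates on all sites before and after every gate, since their variables can afterwards be set to 1.

Let all variables satisfy $0<|z|<1$. Conjugation by $g$ acts on the linear combinations $\sum_x(u_xd_x+v_xd^\dagger_x)$ by a matrix $\mathsf R$. The trace formula for Gaussian operators [17] states that $({\rm tr}\,g)^2=(\prod z)\det(1+\mathsf R)$.

The gates $g_{xy}$ preserve the form $\|u\|^2-\|v\|^2$. The gate $D_x(z)$ sends $(u_x,v_x)$ to $(u_x/z,zv_x)$, so a full layer increases this form strictly. Hence $\mathsf R$ has no eigenvalue of modulus one, and ${\rm tr}\,g\ne0$.

The zero set in the open polydisc is thus contained in the coordinate hyperplanes. If it were nonempty, it would contain one of these hyperplanes, and hence the origin. At the origin, however, the trace equals $\prod\cosh w\ne0$.

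**Proof of (P2).** If $\Phi$ is stable, then so is $\Phi(g\,\cdot\,g')$ for evaluated words $g,g'$. It remains to show that $\Phi\circ\mathcal B_{xy}$ is stable.

Attach $D_x(\xi)$ and $D_y(\xi)$ to a word, on the sides prescribed by (2.3), and fix the other variables in the open disc. Unless the polynomial vanishes identically, it has the form $c(1+\alpha\xi)(1+\alpha'\xi)$, with $c\ne0$ and $|\alpha|,|\alpha'|\le1$.

Up to a constant, the bond multiplies the linear term by $t=\frac{1-\kappa}{1+\kappa}$. Now $1+t(u+u')+uu'\ne0$ for $|u|,|u'|<1$, because $|1+tu|>|t+u|$. Letting $\xi\to1$ proves the claim.

**Proof of (P3).** The gates satisfy $g_{xy}^*=g_{xy}$ and $D(z)^*=\bar zD(1/\bar z)$. Let $F$ be self-conjugate and LY, and put $f=\Phi(gFg')$. Then $\overline{\Phi((gFg')^*)}=\tilde f$, which gives $N^*\preceq N$.

The case $F=1$ shows that

$$
\Phi_\lambda(O)=\Phi(O)+\lambda\,\overline{\Phi(O^*)} \tag{A.1}
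$$

is stable for $|\lambda|\le1$. Hence $|\Phi_\lambda(\Gamma)|\le|\Phi_\lambda(N)|$. Choose $\lambda$ on the unit circle, first to maximize the left side and then to minimize the right side. This gives the two inequalities.

**Proof of (P4).** Replace each site monomial by $D_x$, and each bond monomial by $D_xD_yg_{xy}D_xD_y$ with $w=w'=1$. Call the resulting word $g(z)$. It has at most $4m$ variables.

All eight parity-conserving matrix elements of $g_{xy}$ are nonzero. So $O_1\cdots O_m$ is a linear combination of the Taylor coefficients of $g(z)$, with total weight at most $K^m$. By Cauchy's estimate, each coefficient of $\Phi(g(z)\Gamma)$ is bounded by

$$
\sup_z|\Phi(g(z)N)|\le16^m|\Phi(g(0)N)|\le(16\cosh1)^m|\Phi(P_WN)| .
$$

**Proof of (P5).** The number $\Phi_\lambda(N)$ is either nonzero for all $|\lambda|<1$ or zero for all $\lambda$. By hypothesis, the same holds for

$$
\Phi_\lambda(FP_x)=\Phi(FP_x)+\lambda\,\overline{\Phi(F(1-P_x))}.
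$$

Thus $F(1-P_x)\preceq FP_x$. For words $g,g'$ we can therefore write $\Phi(gFD_x(\xi)g')=p+\xi q$ with $|q|\le|p|$ on the polydisc. The polynomial $p$ has the same zeros there as the LY polynomial $\Phi(gNg')$. Hence $p+\xi q$ is LY, and we let $\xi\to1$.

## Appendix B. Consequences of reflection positivity

The arguments in this appendix are standard [18, 19]. We include them to show that the frustrated rungs do not affect them.

For Hermitian matrices, let $e(A,B;C,D)$ be the lowest eigenvalue of

$$
A\otimes1+1\otimes\bar B+\sum_i(C_i\otimes1-1\otimes\bar D_i)^2 .
$$

Then

$$
2e(A,B;C,D)\ge e(A,A;C,C)+e(B,B;D,D).
$$

Indeed, write a lowest eigenvector as a matrix $c$, and use $c_L=(cc^\dagger)^{1/2}$ and $c_R=(c^\dagger c)^{1/2}$ as trial vectors. The claim follows from the Schwarz inequality $2|{\rm tr}\,c^\dagger CcD|\le{\rm tr}(c_LC)^2+{\rm tr}(c_RD)^2$ [18].

For real $h_j$, let $E(h)$ be the lowest eigenvalue of

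$$
H-J\sum_jh_j(S^z_j+S^z_{j+1})+\tfrac32J\sum_jh_j^2 .
$$

Up to a constant, the longitudinal leg terms of this operator are $\frac J2(S^z_{j,r}+S^z_{j+1,r}-h_j)^2$. Cut the ring through two opposite leg bonds, and represent the spins of one half by $-\bar S$. No rung is cut, so the inequality above applies. The two reflected systems have $h=0$ on the cut bonds.

Choose a minimizer of $E(h)$ with as many zeros as possible. If some $h_j\ne0$, reflection through that bond produces a minimizer with more zeros. Hence

$$
E(h)\ge E_0 . \tag{B.1}
$$

The same bound holds when the transverse couplings of the closing bond are reversed, since a first reflection through that bond removes the reversal.

Take $h$ constant and optimize. In the sector $S^z_{\rm tot}=m$, with or without the reversal, every energy satisfies

$$
E\ge E_0+\frac{2Jm^2}{3L}. \tag{B.2}
$$

Thus $H$ and $\hat H$ have the same ground states, and they are all singlets.

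Finally, consider the unique ground state of Sect. 3, and put $S_q=L^{-1/2}\sum_je^{iqj}S^z_j$. Expanding (B.1) to second order gives $\langle S_q^\dagger(H-E_0)^{-1}S_q\rangle\le C/J$ for $|q|\le\pi/2$. The rung terms commute with $S_q$, so the double commutator gives $\langle S_q^\dagger(H-E_0)S_q\rangle\le CJq^2$. By the Schwarz inequality, $\langle S_q^\dagger S_q\rangle\le C|q|$.

For $r\le L/2$, put

$$
Q=\sum_jf_jS^z_j,\qquad f_j=\frac1L\sum_{0<|q|\le\pi/2}\frac{\cos qj-\cos q(j-r)}{|q|}.
$$

Then $\langle Q^2\rangle\le C(f_0-f_r)$. Summation by parts over $2\pi/r\le|q|\le\pi/2$ gives $f_0-f_r\ge c\ln r-C$, with an absolute constant $c>0$. By rotation invariance,

$$
(f_0-f_r)\,|\mathcal G(0,r)|=|\langle[Q,S_0^yS_r^x]\rangle|\le C\langle Q^2\rangle^{1/2}.
$$

Hence $|\mathcal G(0,r)|\le C(\ln r)^{-1/2}$, as stated in (1.3).
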